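# One forbidden hypergraph is enough: exact transfer and prescribed Turán densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\ge3$ and every finite family $\mathcal F$ of $r$-graphs, we construct a single $r$-graph $F$ whose large extremal hypergraphs are complete multipartite, with extremal $\mathcal F$-free hypergraphs inside the parts. This yields a $3$-graph with $2^{\Omega(n^2)}$ extremal hypergraphs at pairwise edit distance $\Omega(n^3)$, which solves a problem of Balogh, Clemen and Luo. We then show that, for every $r\ge3$, there is an interval in which every polynomial-time computable real number is the Turán density of a single $r$-graph. This includes every rational and every algebraic number in the interval.

## 1. Introduction

Write $\mathrm{ex}(n,\mathcal F)$ and $\pi(\mathcal F)$ for the Turán number and Turán density of a family of $r$-graphs. Forbidden hypergraphs always have at least one edge.

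For graphs, forbidding a finite family gives the same density as forbidding one of its members. For hypergraphs this is false [2]. Complicated behaviour has usually been found first for families, and then carried over to single hypergraphs case by case.

### Previous results

**Extremal constructions.** Balogh, Clemen and Luo [3] found single $3$-graphs of positive Turán density with exponentially many extremal hypergraphs, all within edit distance $O(n^2)$ of each other. They asked for a single hypergraph with $\omega(1)$ extremal hypergraphs that are far apart, as is conjectured for the tetrahedron. Finite families with rich sets of extremal hypergraphs are known [6, 10]. Li and Liu [8] found a single $3$-graph with infinite stability number. Their constructions are shown to be asymptotically extremal, and the separation constant depends on the pair of constructions.

**Values.** Liu and Pikhurko [11] proved that the densities of possibly infinite families fill an interval $[1-\delta_r,1]$. Li, Liu and Liu found finite families with transcendental density (see [9]). For single $r$-graphs, Ai, Ding, Liu and Yang [1] obtained unbounded algebraic degree, and Xiao and Yang [12] showed that every real number field is generated by such a density. Chen and Liu showed that these densities are dense in $[r!/r^r,1]$ for large $r$ (see [12]). These results for finite families and single hypergraphs do not prescribe the value itself.

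**Decidability.** Li and Liu [9] proved that comparison with one particular rational threshold is undecidable, for single $3$-graphs and, when $r\ge4$, for finite families.

### New results

In a vertex-coloured hypergraph, a set is *rainbow* if its vertices have distinct colours. An $r$-graph is *$s$-partite* if it has an $s$-colouring in which all edges are rainbow. The members of any finite family are $s$-partite for some $s$.

Let $\mathcal G_m(\mathcal F)$ be the class of $r$-graphs with a partition into $m$ parts such that every edge is rainbow or lies inside a part, and every part is $\mathcal F$-free. Put
$$\lambda_m=\frac{m(m-1)\cdots(m-r+1)}{m^r},$$
and let $e_r$ be the elementary symmetric polynomial of degree $r$.

**Theorem 1 (exact transfer).** *For $s\ge r\ge3$ there is $m_0=m_0(r,s)$ with the following property. Given $m\ge m_0$ and a nonempty finite family $\mathcal F$ of $s$-partite $r$-graphs, one can explicitly construct an $r$-graph $F$ such that, for all large $n$, the extremal $F$-free $r$-graphs are exactly the $n$-vertex members of $\mathcal G_m(\mathcal F)$ with the most edges. Thus*
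$$\mathrm{ex}(n,F)=\max_{n_1+\dots+n_m=n}\Big(e_r(n_1,\dots,n_m)+\sum_i\mathrm{ex}(n_i,\mathcal F)\Big).$$
*Every maximiser has $n_i=(1/m+o(1))n$, and $\pi(F)=\lambda_m+\pi(\mathcal F)/m^{r-1}$.*

The *edit distance* of two $n$-vertex hypergraphs is the least number of edge changes that makes them isomorphic.

**Theorem 2.** *There are a $3$-graph $F$ and $c>0$ such that, for every large $n$, there are at least $2^{cn^2}$ $F$-free $3$-graphs with $n$ vertices and exactly $\mathrm{ex}(n,F)$ edges, any two of which have edit distance at least $cn^3$.*

Call a real number *tame* if an algorithm approximates it within $2^{-k}$ in time $2^{o(k)}$. All polynomial-time computable reals are tame, including all real algebraic numbers and all rational multiples of $e$.

**Theorem 3 (prescribed densities).** *For every $r\ge3$ there is an interval $\mathcal I_r$ of positive length such that every tame number in $\mathcal I_r$ is the Turán density of a single $r$-graph.*

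Some computability hypothesis is necessary, since the density of every finite family is computable [7, 9].

**Corollary 4.** *Let $r\ge3$.*

1. *Some single $r$-graph has transcendental Turán density.*
2. *For every rational $q$ in the interior of $\mathcal I_r$, each of $\pi(F)=q$, $\pi(F)\le q$ and $\pi(F)\ge q$ is undecidable for a single input $r$-graph $F$.*
3. *There is $\delta_r>0$ such that every tame number in $[1-\delta_r,1)$ is the Turán density of a finite family of $r$-graphs.*

The hypergraphs we construct are very large, and $\mathcal I_r$ is very short. We do not decide whether every finite-family density is itself the density of a single $r$-graph.

Products have been used to pass from special families to single hypergraphs in [8, 9, 12]. We use a power of a complete graph as a colouring gadget, following [4]. Encoding computations in the links of root vertices appears in [9], and averaging over cyclic shifts appears in [12]. The cut graphs of Section 4 come from [6, 8].

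## 2. Standard tools

A *homomorphism* $G\to H$ maps each edge onto an edge. We call $H$ *$\mathcal F$-hom-free* if no member of $\mathcal F$ maps to it. We say that $H$ *covers pairs* if every two vertices lie in a common edge.

For a probability vector $x$ on $V(H)$, let $P_H(x)=r!\sum_{e\in H}\prod_{v\in e}x_v$, and let $\lambda(H)=\max_xP_H(x)$. If $G\to H$, then $\lambda(G)\le\lambda(H)$. We use four known facts.

* **(F1)** $\pi(\mathcal F)$ is the supremum of $\lambda(H)$ over the $\mathcal F$-hom-free $H$ that cover pairs [7].
* **(F2)** An $F$-free $r$-graph on $n$ vertices can be made $F$-hom-free by deleting $o(n^r)$ edges. This is a standard consequence of the removal lemma [13].
* **(F3)** A $K_m$-free graph on $n$ vertices has at most $\binom{m-1}{j}(\frac n{m-1})^j$ cliques of order $j$ [14].
* **(F4)** Let $m\ge3$, and let $\mathcal B$ be a nonempty finite set. Let $K_m^{\mathcal B}$ be the graph on $\mathbb Z_m^{\mathcal B}$ in which two vectors are adjacent if they differ in every coordinate. Every proper $m$-colouring of $K_m^{\mathcal B}$ is a coordinate projection followed by a permutation of the colours [4].

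## 3. Proof of Theorem 1

Let $m$ be large in terms of $r$ and $s$. Write $\mathcal G=\mathcal G_m(\mathcal F)$ and $k=m^3$. Colours are elements of $\mathbb Z_m$.

For a vertex $x$ of an $r$-graph, let $\deg(x)$ be the probability that $x$ and $r-1$ independent uniformly random vertices form an edge.

### 3.1 The construction

**The separator $E$.** Take a sequence $P_1,\dots,P_h$ of two-element subsets of $[r]$. It consists of $P_1=\{2,3\}$ followed by $k$ *rounds*, each of which lists all two-element subsets.

Start with an ordered edge $f_0$. Let $f_i$ agree with $f_{i-1}$ in the positions $P_i$ and have new vertices elsewhere. Finally, using new vertices, extend $f_h$ to a complete $s$-partite $r$-graph $K$ large enough to contain a member of $\mathcal F$.

The *ends* of $E$ are the first two vertices of $f_0$. The first end lies in no edge other than $f_0$. The separator has two immediate properties.

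* **(E1)** In a copy of $E$ in a member of $\mathcal G$, the ends lie in different parts. Indeed, two edges sharing two vertices are both rainbow or both inside the same part. If $f_0$ were inside a part, then $K$ would be too.
* **(E2)** Every rainbow $m$-colouring of $f_0$ extends to an $m$-colouring of $E$ with all edges rainbow.

For an $r$-graph $H$, let $L_0$ be the set of edges that lie in a complete $r$-graph $K_s^r$. Let $L_{j+1}\supseteq L_j$ be the set of edges sharing at least two vertices with an edge of $L_j$. Let $\Gamma_j$ be the graph of pairs covered by $L_j$.

* **(E3)** If $xy\in\Gamma_k$, some homomorphism $E\to H$ sends the ends to $x$ and $y$, in this order.

To see this, choose edges $g_0\supseteq\{x,y\},g_1,\dots,g_k$ with $g_k\in L_0$ and $|g_{i-1}\cap g_i|\ge2$. Map $f_0$ and $f_1$ to an ordering of $g_0$ that begins with $x,y$. In round $i$, keep the same ordered image until the listed pair of positions is occupied by two vertices of $g_{i-1}\cap g_i$. At that point switch to an ordering of $g_i$, and keep it for the rest of the round. Finally map $K$ onto a $K_s^r$ containing $g_k$.

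**Test graphs.** Let $T_0$ be a single edge with three marked vertices $a,b,c$. Let $T_1,T_2,\dots$ be copies of the members of $\mathcal F$. All these graphs are disjoint. The *terminals* are $a,b,c$ and all vertices of $T_1,T_2,\dots$.

A colouring $\sigma$ of the terminals is *bad* if $\sigma(a)=\sigma(b)\ne\sigma(c)$, or if $\sigma$ is constant on some $T_i$ with $i\ge1$. Let $\mathcal B$ be the set of bad colourings.

**The graph $W$.** Start with $K_m^{\mathcal B}$. For each terminal $x$, add a tree of depth $4$ rooted at $x$. The root has label $0$. A node of label $i$ and depth less than $4$ has one child of each label in $\mathbb Z_m\setminus\{i\}$. Identify each leaf of label $i$ with the vertex $(\sigma(x)+i)_{\sigma\in\mathcal B}$ of $K_m^{\mathcal B}$.

* **(W)** A colouring of the terminals extends to a proper $m$-colouring of $W$ if and only if it is bad.

Indeed, the projection of $K_m^{\mathcal B}$ to a coordinate $\sigma$ has exactly one proper extension to $W$. It gives colour $\sigma(x)+i$ to the nodes of label $i$ in the tree of $x$. Now apply (F4), noting that permuting the colours preserves badness.

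**The hypergraph $F$.** Replace each edge of $W$ by a separator with those ends and otherwise new vertices. A terminal is always used as the first end. Then add the test graphs.

By (E1), a copy of $F$ in a member of $\mathcal G$ would give a proper colouring of $W$. By (W), the terminals would then be badly coloured, contrary to the definition of $\mathcal G$. Hence **every member of $\mathcal G$ is $F$-free.**

### 3.2 Hom-free hypergraphs

**Lemma 5.** *If $H$ is $F$-hom-free and $\deg(x)\ge\lambda_m-m^{-3}$ for every vertex $x$, then $H\in\mathcal G$.*

*Proof.* Implicit constants depend only on $r$ and $s$. Let $\mu$ be the uniform probability measure on $V(H)$. Let $d_j(x)$ be the measure of the set of non-neighbours of $x$ in $\Gamma_j$, including $x$ itself. Put $\Gamma=\Gamma_k$.

By a union bound, $x$ and $s-1$ random vertices span a $K_s^r$ with probability $1-O(1/m)$. Thus $d_j(x)\le d_0(x)=O(1/m)$.

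Given a clique $(q_i)_{i\in\mathbb Z_m}$ in $\Gamma$, put $Z_0(i)=\{q_i\}$. Let $Z_{h+1}(i)$ be the set of vertices that have a $\Gamma$-neighbour in $Z_h(j)$ for every $j\ne i$. These sets increase with $h$. We claim that there is a clique for which
$$V(H)=\bigcup_iZ_4(i).\tag{1}$$

Suppose first that $\Gamma$ has a clique on $m+1$ vertices, say $q$ and the $q_i$. Then every $Z_1(i)$ contains $q$, so every $Z_2(i)$ contains all neighbours of $q$. Every vertex has a common neighbour with $q$, so $Z_3(i)=V(H)$.

Now suppose that $\Gamma$ is $K_{m+1}$-free. Fix $x$, and choose $j<k$ such that $L_{j+1}\setminus L_j$ contributes at most $1/k$ to $\deg(x)$. Put $d=d_j(x)$.

Consider an edge through $x$. If it is in $L_j$, its other vertices form a clique in the $\Gamma_j$-neighbourhood of $x$, and this neighbourhood is $K_m$-free. If it is not in $L_{j+1}$, its other vertices are all non-neighbours of $x$ in $\Gamma_j$. By (F3),
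$$\lambda_m-2m^{-3}\le\lambda_m\Big(\frac{1-d}{1-1/m}\Big)^{r-1}+d^{r-1}.$$
At $d=1/m$ the right side is at most $\lambda_m+m^{-2}$. For $d=O(1/m)$ its derivative is $-(r-1)+O(1/m)$. Therefore
$$d_k(x)\le d\le\frac1m+\frac{1/2+O(1/m)}{m^2}\le\delta:=\frac1{m-0.6}.$$

As $(m-1)\delta<1$, we can choose a clique $(q_i)$ greedily. Fix $i\ne j$, and let $S$ be the common neighbourhood of the $q_l$ with $l\ne i,j$. Then $\mu(S)\ge1-(m-2)\delta=1.4\delta$, so every vertex has a neighbour in $S$.

The graph $\Gamma[S]$ is triangle-free. Hence, for each of its edges, the neighbourhoods of the two endpoints cover a subset of $S$ of measure at least $2(\mu(S)-\delta)>\mu(S)/2$. Apply this to $q_iq_j$ and to an edge at an arbitrary $u\in S$. The two covered sets meet, so $u$ is within distance $3$ of $\{q_i,q_j\}$ in $\Gamma[S]$.

A vertex of $S$ with a neighbour in $Z_h(i)$ lies in $Z_{h+1}(j)$, and symmetrically. So $S\subseteq Z_3(i)\cup Z_3(j)$. Thus every vertex has a neighbour in $Z_3(i)\cup Z_3(j)$ for all $i\ne j$. It therefore has neighbours in at least $m-1$ of the sets $Z_3(i)$, which proves (1).

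Choose a colour $\varphi(v)$ with $v\in Z_4(\varphi(v))$ for each $v$. Suppose that this colouring does not witness $H\in\mathcal G$. Then some edge is neither rainbow nor monochromatic, or some colour class contains a member of $\mathcal F$. Map the corresponding test graph onto this configuration so that it is badly coloured. Map the other test graphs into a $K_s^r$ of $H$. Through $\varphi$, the terminals receive a bad colouring $\sigma$.

Map each $w\in\mathbb Z_m^{\mathcal B}$ to $q_{w(\sigma)}$. Going down the tree of $x$, map each node of depth $h$ and label $i$ to a neighbour of its parent's image in $Z_{4-h}(\sigma(x)+i)$. The two rules agree on the leaves, so we obtain a homomorphism $W\to\Gamma$. By (E3), it extends to $F\to H$, a contradiction. ∎

### 3.3 Density and stability

Put $\pi=\pi(\mathcal F)$ and $\theta=\lambda_m+\pi m^{1-r}$. Every member of $\mathcal F$ maps to $K_s^r$, so $\pi\le1-1/\binom sr$.

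We claim that $p(y)=r!e_r(y)+\pi\sum_iy_i^r$ is maximised, over probability vectors in $\mathbb R^m$, only at the uniform vector. At a maximiser,
$$(1-\pi)\sum_iy_i^r\le1-p(y)=O(1/m),$$
so $\max_iy_i\to0$ as $m\to\infty$. Fix $y_1+y_2$ and all other coordinates. The derivative of $p$ with respect to the product $y_1y_2$ is
$$r!\,e_{r-2}(y_3,\dots,y_m)-\pi r\sum_{j=0}^{r-2}y_1^jy_2^{r-2-j}.$$
This tends to $r(r-1)>0$ as $m\to\infty$. So $y_1=y_2$, and the claim follows by symmetry.

From now on $m$ is fixed and $n\to\infty$. Let $g(n)$ be the largest size of an $n$-vertex member of $\mathcal G$. The claim gives $g(n)=(\theta+o(1))\binom nr$. It also shows that every member of $\mathcal G$ with density $\theta-o(1)$ has the following property.

> $(*)$ There is a partition into parts $V_i$, $i\in\mathbb Z_m$, of sizes $(1/m+o(1))n$, such that all but $o(n^r)$ rainbow $r$-sets are edges.

To *prune* a hypergraph, repeatedly delete a vertex whose current value of $\deg$ is below $\lambda_m-m^{-3}$. Note that $\pi(F)\ge\theta\ge\lambda_m$. So pruning an $F$-free hypergraph of density $\pi(F)-o(1)$ deletes only $o(n)$ vertices. Otherwise, after $\varepsilon n$ deletions, the density would exceed $\pi(F)$ by a positive constant.

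Given such a hypergraph, apply (F2), prune, and apply Lemma 5. This shows that **$\pi(F)=\theta$, and every $F$-free $r$-graph of density $\theta-o(1)$ satisfies $(*)$.**

### 3.4 The exact result

**Lemma 6.** *Suppose that $H$ is $F$-free, satisfies $(*)$, and has $\deg(x)\ge\lambda_m-m^{-3}$ for all $x$. Then $H\in\mathcal G$ for large $n$.*

*Proof.* Put $\gamma=m^{-2r}$. Say that $x$ *sees* the colour $j$ if, for some set $I\ni j$ of $r-1$ colours, at least $\gamma n^{r-1}$ transversals of $(V_i)_{i\in I}$ form an edge with $x$.

*Claim.* Let $\varphi$ colour some of the vertices so that each coloured vertex $x$ sees all colours other than $\varphi(x)$. Then no edge contains coloured vertices $a,b,c$ with $\varphi(a)=\varphi(b)\ne\varphi(c)$, and no colour class contains a member of $\mathcal F$.

Suppose otherwise, and identify the corresponding test graph $T$ with the offending configuration. Colour its terminals by $\varphi$, and colour the other test graphs so that their edges are rainbow. The terminal colouring is bad, so it extends properly to $W$.

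Consider a separator with first end $x\in V(T)$. Its second end has some colour $j\ne\varphi(x)$. Take a set $I$ witnessing that $x$ sees $j$. Colour $f_0\setminus\{x\}$ bijectively with $I$, keeping the colour of the second end. Using (E2) on all separators, we obtain a colouring of $F-V(T)$ with all edges rainbow.

Map each vertex of $F-V(T)$ independently to a uniformly random vertex of the part $V_i$ of its colour. With probability $1-o(1)$, the whole map is injective and preserves all edges disjoint from $V(T)$.

The remaining edges, apart from those of $T$, are the edges $f_0$ just considered. They are pairwise disjoint outside $V(T)$. So they are preserved independently, each with probability at least $\gamma$. Hence $F\subseteq H$ for large $n$. This contradiction proves the claim.

Call $x\in V_i$ *typical* if it sees every colour other than $i$. By $(*)$, all but $o(n)$ vertices are typical. By the claim, any $r-1$ typical vertices in an edge are rainbow or monochromatic. So a vertex $x$ that fails to see two colours has
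$$\deg(x)\le\frac{(m-2)\cdots(m-r)}{m^{r-1}}+m^{2-r}+\gamma m^{r-1}+o(1).$$
The first term equals $\lambda_m(1-\frac{r-1}{m-1})$. Thus $\deg(x)<\lambda_m-m^{-3}$, a contradiction.

Every vertex therefore sees at least $m-1$ colours. Applying the claim to a colouring of all the vertices gives $H\in\mathcal G$. ∎

Add a vertex to one part of a largest member of $\mathcal G$, together with all rainbow edges through it. The result is still in $\mathcal G$, so
$$g(n)-g(n-1)\ge(\lambda_m-o(1))\frac{n^{r-1}}{(r-1)!}.\tag{2}$$

Let $H$ be $F$-free with $|H|\ge g(n)$. Pruning deletes $j=o(n)$ vertices, and by Lemma 6 it leaves some $H'\in\mathcal G$. If $j\ge1$, then (2) gives $|H'|>g(n-j)$, which is impossible. So $H\in\mathcal G$, and Theorem 1 follows. ∎

## 4. Proof of Theorem 2

A *cut graph* is a $3$-graph on a set $A\sqcup B$, specified by a bipartition of $B$ for each $a\in A$. Its edges are the triples $abb'$ such that the bipartition of $a$ separates $b$ from $b'$. Let $\mathcal F$ consist of all $3$-graphs on at most $55$ vertices that are not subgraphs of cut graphs.

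Blow-ups of cut graphs are cut graphs, so blow-ups of $\mathcal F$-free graphs are $\mathcal F$-free. We can therefore use Zykov symmetrisation. If two vertices lie in no common edge and have different links, replace the twin class of the one with smaller degree by clones of the other. This does not decrease the number of edges, and it reduces the number of twin classes. Hence some extremal graph is a blow-up of an $\mathcal F$-free graph $J$ that covers pairs.

Suppose that $J$ has a set $S$ of four vertices. Add a covering edge for each pair in $S$ to get a vertex set $U$ with $|U|\le10$. Do the same for $U$ to get $U'$ with $|U'|\le55$. Then $J[U']$ lies in a cut graph.

No edge contains two vertices of $A$, so $U$ contains at most one vertex $a\in A$. Three vertices of $S$ lie in $B$. Each pair of them lies in an edge inside $U$, which must contain $a$. But a bipartition cannot separate three vertices pairwise. Thus $J$ has at most three vertices, and
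$$\mathrm{ex}(n,\mathcal F)\le\lfloor n/3\rfloor\lfloor(n+1)/3\rfloor\lfloor(n+2)/3\rfloor.$$
Every cut graph with $|A|=\lfloor n/3\rfloor$ and all bipartitions balanced attains this bound.

Take $F$ from Theorem 1, and fix an extremal $F$-free graph on $n$ vertices. We may replace the graph inside its first part by any such cut graph on that part. Put $\alpha=|A|$ and $\beta=|B|$. Both are $\Theta(n)$. The choices are described by the $2^{\alpha\beta-o(n^2)}$ zero-one $A\times B$ matrices with $\lfloor\beta/2\rfloor$ ones in each row.

If two matrices differ in $h_a$ places in row $a$, then the number of edges in which their graphs differ is
$$\sum_ah_a(\beta-h_a)\ge\frac\beta2\sum_a\min(h_a,\beta-h_a).$$
The graphs within $cn^3$ edge changes of a fixed labelled graph are within $2cn^3$ changes of each other. For small $c>0$, they therefore arise from at most
$$2^\alpha\sum_{j\le4cn^3/\beta}\binom{\alpha\beta}{j}\le2^{\alpha\beta/2}$$
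matrices. There are only $n!=2^{o(n^2)}$ relabellings. So greedy selection gives $2^{\alpha\beta/2-o(n^2)}$ extremal graphs at pairwise edit distance at least $cn^3$. Decreasing $c$ finishes the proof. ∎

## 5. A quadratic optimisation problem with prescribed value

To prove Theorem 3, we construct finite families with prescribed density. Their members must be $s$-partite for one fixed $s$, so that a single value of $m$ serves in Theorem 1. We first solve an auxiliary problem.

A *structure* is a set with unary and binary relations from a fixed finite language. Distinct elements are *related* if some binary relation holds between them.

The *type* $\tau(u,v)$ records whether $u=v$ and which relations hold on $\{u,v\}$. If $\tau=\tau(u,v)$, write $\tau^{\rm op}=\tau(v,u)$. The *sort* of $u$ is $\tau(u,u)$. A *pattern* of length $j$ is a sequence of types $\tau_1,\dots,\tau_j$. An *occurrence* of it is a sequence $u_0,\dots,u_j$ with $\tau(u_{i-1},u_i)=\tau_i$ for all $i$.

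**Lemma 7.** *There are a class $\mathcal K$ of finite structures defined by finitely many universal axioms, a rational number $v_0$, and rational numbers $q(\tau)=q(\tau^{\rm op})$ with the following properties.*

1. *In a member of $\mathcal K$, each element is related to at most $20$ others, and related elements have different sorts.*
2. *For each tame $\beta\in[1,2]$ there is a finite set of patterns such that the class $\mathcal K_\beta$ of members of $\mathcal K$ avoiding them satisfies*
$$\sup_{A\in\mathcal K_\beta}\max_XQ_A(X)=v_0+\frac\beta{100},\qquad Q_A(X)=\sum_{u,v\in A}q(\tau(u,v))X_uX_v.$$
*Here $X$ ranges over probability vectors on $A$. Every occurrence of one of these patterns in a member of $\mathcal K$ consists of distinct elements.*

*Proof.* The value will be a discounted sum over a tree. One branch carries the digits of $\beta$, and the rest carries a computation that checks them. A wrong digit forces the loss of a vertex worth more than all the remaining digits.

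**The machine.** Put $B_0=0$. For $k\ge1$, compute an integer $B_k$ with $\frac12\le100^k\beta-B_k\le\frac52$. Then $a_k=B_k-100B_{k-1}$ lies in $[250]=\{1,\dots,250\}$, and $\beta=\sum_{k\ge1}a_k100^{-k}$. Some program $e$ computes $a_k$ in time $2^{o(k)}$.

Fix a deterministic one-tape machine $\mathsf U$, independent of $\beta$. Its head starts on an end marker in square $0$. Squares $1,2,\dots$ hold an infinite input over the alphabet $\{0,1\}\times[250]$. The machine reads a self-delimiting program from the first track and simulates it to produce successive digits. It rejects at the first disagreement with the second track.

Let $\omega$ be the input with tracks $e000\dots$ and $a_1a_2\dots$. On $\omega$ the machine runs forever. Simulation has polynomial overhead, so there is $k_0\ge\max(|e|,5)$ with the following property. If the first track begins with $e$ and the first wrong digit is in place $k>k_0$, then $\mathsf U$ rejects within $2^{k-4}$ steps.

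**The intended structure.** The infinite structure $\mathfrak A$ has three kinds of element:

* *cells* $(i,j)$, for integers $i,j\ge0$;
* *ray elements* $p_1,p_2,\dots$;
* one *spare* element.

The *origin* is $o=(0,0)$, also denoted $p_0$.

Unary relations mark the kinds, the origin, and the *bottom* cells $(i,0)$. They also assign symbols. The element $p_k$ carries $\omega_k$. The cell $(i,j)$ carries the content of square $i$ at time $j$ in the run on $\omega$, including the state if the head is there. The *reward* $b(v)$ is $1$ for a cell, and it is the digit in the symbol for a ray element.

The binary relations are:

* $C_{\xi\zeta}$ from $(i,j)$ to $(2i+\xi,2j+\zeta)$, for $\xi,\zeta\in\{0,1\}$, and Next from $p_k$ to $p_{k+1}$. These are the five *tree relations*. Their targets from $v$, other than $v$ itself, are the *children* of $v$.
* Right from $(i,j)$ to $(i+1,j)$, and Up from $(i,j)$ to $(i,j+1)$.
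* Link from $p_k$ to $(k,0)$.
* $S_j(c,c')$, for $j\in[250]$, when $c$ and $c'$ are children, possibly equal, of an element with reward $j$.

Each element is related to at most $20$ others. Add unary relations giving a $21$-colouring in which related elements have different colours.

**The axioms.** The class $\mathcal K$ is defined by the following universal statements. They hold in $\mathfrak A$ and do not depend on $\beta$. Each applies whenever the elements it mentions exist.

* **(A1)** Each element has exactly one kind and one colour. Each cell has exactly one tape symbol, and each ray element has exactly one input letter. There is at most one origin, and it is a cell. Each element is related to at most $20$ others, all with colours different from its own.
* **(A2)** The relations $C_{\xi\zeta}$, Right and Up join cells to cells. Next goes from the origin or a ray element to a ray element. Each tree relation is a partial function. Each element is the target of at most one instance of the tree relations in total. Also $C_{00}(o,o)$ holds.
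* **(A3)** Right holds from $C_{0\zeta}(v)$ to $C_{1\zeta}(v)$. If $\mathrm{Right}(v,v')$, then Right holds from $C_{1\zeta}(v)$ to $C_{0\zeta}(v')$. The analogous statements hold for Up. Also $\mathrm{Link}(o,o)$ holds, and $\mathrm{Link}(u,v)$, $\mathrm{Next}(u,u')$, $\mathrm{Right}(v,v')$ together imply $\mathrm{Link}(u',v')$.
* **(A4)** The origin is a bottom cell carrying the end marker and the initial state. A right neighbour of a bottom cell is a bottom cell carrying an input letter. A cell linked to a ray element carries the same letter. No cell carries the rejecting state.
* **(A5)** If $\mathrm{Right}(v^-,v)$, $\mathrm{Right}(v,v^+)$ and $\mathrm{Up}(v,v')$, then the symbol of $v'$ follows from those of $v^-,v,v^+$ by the transition rule of $\mathsf U$. Here $v^-$ is omitted if $v$ carries the end marker.
* **(A6)** If $c,c'$ are children of $v$, possibly equal, then $S_{b(v)}(c,c')$.

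Part 1 follows from (A1). By (A2), the descendants of the origin, including the origin, form a tree. We identify them with elements of $\mathfrak A$ by following tree relations from $o$, although their symbols may differ from those in $\mathfrak A$. Let $d(v)$ denote depth in this tree.

Define $\mathcal K_\beta$ by forbidding a descendant $p_k$ with $1\le k\le k_0$ and a letter other than $\omega_k$. This forbids finitely many patterns, all of length at most $k_0$. Their occurrences descend the tree, so they have distinct elements.

**The quadratic form.** Put $X_o=0$ if there is no origin, and define
$$Q_A(X)=2X_o\sum_vX_v-\sum_{v\text{ not spare}}\frac{100X_v^2}{b(v)}+\sum_{c\text{ child of }v}\frac{20X_vX_c}{b(v)}-\sum_j\sum_{S_j(c,c')}\frac{X_cX_{c'}}j.$$
The symmetrised coefficients depend only on types, and this defines $q$.

Let $Y_v=10X_v-\sum_{c\text{ child of }v}X_c$. By (A6),
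$$Q_A(X)\le2X_o-\sum_{v\text{ not spare}}Y_v^2/b(v).$$
Telescoping gives $X_o=\sum10^{-d(v)-1}Y_v$, summed over the descendants. Completing squares, we get
$$Q_A(X)\le\mathrm{val}(A):=\sum_{v\text{ descendant}}b(v)\,100^{-d(v)-1}.\tag{3}$$

Let $v_0$ be the total contribution of the cells of $\mathfrak A$ to this sum. It is rational, since there are $3\cdot4^{d-1}$ cells of depth $d\ge1$. The ray of $\mathfrak A$ contributes $\beta/100$.

**Lower bound.** Truncate $\mathfrak A$ at a finite depth, keeping the spare element. Solve $Y_v=b(v)10^{-d(v)-1}$ for $X$, from the leaves upwards. The solution is nonnegative, and
$$9\sum_vX_v\le\sum_vY_v\le\tfrac16+\tfrac{250}{90}<9.$$
Give the remaining mass to the spare element. Then equality holds in (3). Letting the depth grow shows that the supremum is at least $v_0+\beta/100$.

**Upper bound.** Let $A\in\mathcal K_\beta$. If every descendant $p_k$ has reward $a_k$, then $\mathrm{val}(A)\le v_0+\beta/100$. Otherwise let $k>k_0$ be the first wrong place.

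Suppose that all cells of $[0,2^{k-2})^2$ are descendants. By induction, (A3) forces the intended Right and Up relations on them, and the intended links from $p_1,\dots,p_k$. By (A4), the bottom row begins an input with program $e$ and first wrong digit in place $k$. By (A5), the cells with $i+j<2^{k-2}$ display the run on that input. They include a rejecting state, contrary to (A4).

So some cell of depth at most $k-2$ is missing, which loses at least $100^{1-k}$. The ray elements from $p_k$ onwards contribute at most $\sum_{j\ge k}250\cdot100^{-j-1}<3\cdot100^{-k}$. Again $\mathrm{val}(A)\le v_0+\beta/100$. ∎

## 6. From structures to hypergraphs

We encode a structure by a $3$-graph in which edges record the types of pairs. A cyclic symmetry will prevent these records from changing the optimal weights. Throughout, $\|\cdot\|$ is the Euclidean norm, and "type" means a type that occurs in $\mathcal K$.

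### 6.1 The encoding

Choose positive integers $K_0,K_1$ such that each $w(\tau)=K_0+K_1q(\tau)$ is an even integer at least $4$. Choose a large odd $p$ and ordered blocks $I_\tau=I_{\tau^{\rm op}}\subseteq\mathbb Z_p$ of size $2w(\tau)\le p/100$. Blocks belonging to different sets $\{\tau,\tau^{\rm op}\}$ are disjoint.

Define $f:\mathbb Z_p\to\mathbb Z$ by $f(0)=-2$, $f(\pm1)=1$, and $f=0$ elsewhere. Put
$$c(\tau(u,v))=\begin{cases}w(\tau(u,u))/2&\text{if }u=v,\\1&\text{if }u\ne v\text{ have the same sort},\\0&\text{otherwise.}\end{cases}$$
Let $I(\tau,h)$ consist of the first $w(\tau)+c(\tau)f(h)$ elements of $I_\tau$. Note that $I(\tau(u,u),0)=\varnothing$.

Let $L$ be a sufficiently large multiple of $2p$. Take a set $R$ of $L$ *roots*, split into equal classes $R_g$ for $g\in\mathbb Z_p$. A *label* is a pair consisting of a sort and an element of $\mathbb Z_p$. Assign pairwise edge-disjoint perfect matchings of $R$ to the labels.

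For $A\in\mathcal K$, the $3$-graph $G(A)$ has vertex set $R\sqcup(A\times\mathbb Z_p)$. The label of $(v,i)$ is the sort of $v$ together with $i$. The edges are:

* all triples of roots;
* $(v,i)$ together with any pair of roots outside the matching of its label;
* $(u,i)$ and $(v,j)$ together with any root in a class $R_g$ with $g\in i+j+I(\tau(u,v),i-j)$.

For non-root vertices $y,y'$, let $N(y,y')$ be the set of roots that form an edge with them. It is empty if $y=y'$. Put
$$z(A)=\frac{K_0+K_1\max_XQ_A(X)}p.$$
For a probability vector $\nu$ on $R$, write $\eta_\rho=\nu_\rho-1/L$.

**Lemma 8.** *There is a constant $C$, independent of $A$ and $L$, such that every nonnegative weighting $x$ of $A\times\mathbb Z_p$ with total weight $t$ satisfies*
$$\sum_{y,y'}x_yx_{y'}\,\nu(N(y,y'))\le t^2\big(z(A)+CL\|\eta\|^2\big).$$

*Proof.* Let $M_g$ be the symmetric zero-one matrix recording whether $R_g\subseteq N(y,y')$. Put $\zeta_g=\nu(R_g)-1/p$. The left side equals
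$$\frac1p\sum_gx^TM_gx+\sum_g\zeta_g\,x^TM_gx.\tag{4}$$

Let $X_v=\sum_ix_{v,i}$, let $\bar x_{v,i}=X_v/p$, and let $\delta=x-\bar x$. Write $\delta_v=(\delta_{v,i})_{i\in\mathbb Z_p}$. For a sort $a$, let $\delta_a$ be the sum of $\delta_v$ over the elements $v$ of that sort. Put
$$D^2=\sum_v\|\delta_v\|^2+\sum_a\|\delta_a\|^2.$$

The matrix $\Lambda=(-f(i-j))_{i,j}$ is the Laplacian of the $p$-cycle. It annihilates constant vectors, and its eigenvalues on their orthogonal complement are at least some $\kappa>0$. Hence
$$\begin{aligned}\sum_gx^TM_gx&=\sum_{u,v}w(\tau(u,v))X_uX_v-\sum_a\delta_a^T\Lambda\delta_a-\sum_v\Big(\frac{w(\tau(v,v))}2-1\Big)\delta_v^T\Lambda\delta_v\\&\le p\,z(A)t^2-\kappa D^2.\end{aligned}$$

Shifting all indices by $1$ takes $M_g$ to $M_{g+2}$. As $p$ is odd, $\bar x^TM_g\bar x$ is independent of $g$. Since $\sum_g\zeta_g=0$, the second sum in (4) equals $\sum_g\zeta_g(x+\bar x)^TM_g\delta$.

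In a fixed row of $M_g$, the entry in column $(v,j)$ depends only on $j$ and the sort of $v$, except for at most $21$ elements $v$. So each coordinate of $M_g\delta$ is $O(D)$, with a constant independent of $A$ and $L$. Thus (4) is at most
$$z(A)t^2-\kappa D^2/p+O(tD\|\zeta\|)\le z(A)t^2+O(t^2\|\zeta\|^2).$$
Finally, $\|\zeta\|^2\le L\|\eta\|^2$ by Cauchy–Schwarz. ∎

### 6.2 The weights of the roots

Call a $3$-graph containing $R$ *framed* if:

* every edge meets $R$;
* the link of each non-root vertex avoids at least one of the chosen matchings;
* $|N(y,y')|\le L/100$ for all non-roots $y,y'$.

A non-root vertex is *definite* if its link avoids exactly one of the matchings. Every $G(A)$ is framed.

Put $\mu_0=1-3/L+2/L^2$ and $\mu_1=1-2/L$, and define
$$\Phi_z(t)=\mu_0(1-t)^3+3\mu_1(1-t)^2t+3z(1-t)t^2,\qquad\psi(z)=\max_{0\le t\le1}\Phi_z(t).$$
Since $\mu_1>\mu_0$, we have $\psi(0)>\mu_0$. Giving weight $(1-t)/L$ to each root and $tX_v/p$ to each $(v,i)$ shows that
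$$\lambda(G(A))\ge\psi(z(A)).\tag{5}$$

**Lemma 9.** *Let $H$ be framed, and let $x$ be a probability vector with $P_H(x)\ge\mu_0$. Write the root weights as $(1-t)\nu$, where $\nu$ is a probability vector. If $L$ is large, then $t\le2/L$, every root has positive weight, and*
$$P_H(x)\le\Phi_0(t)-\tfrac12\|\eta\|^2+3(1-t)\sum_{y,y'\text{ definite}}x_yx_{y'}\,\nu(N(y,y')).$$

*Proof.* Put $Y=1-t$. In this proof $o(1)$ refers to $L\to\infty$. As $P_H(x)\le1-t^3$, we have $t=o(1)$.

Triples of roots contribute at most $Y^3(1-3\sum\nu_\rho^2+2\sum\nu_\rho^3)=Y^3(\mu_0-\Theta)$, where
$$\Theta=\sum_\rho\eta_\rho^2(3-6/L-2\eta_\rho)\ge(1-4/L)\|\eta\|^2.$$
Every term of this sum is nonnegative.

If the link of $y$ avoids the matching $J$, then the edges consisting of $y$ and two roots contribute at most
$$3Y^2x_y\Big(1-\sum_{\rho\rho'\in J}(\nu_\rho+\nu_{\rho'})^2\Big)\le3Y^2x_y\mu_1.\tag{6}$$

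From $\mu_0\le1-Y^3+Y^3(\mu_0-\Theta)$ we get $Y^3\Theta\le9t/L$. Hence $\sum|\eta_\rho|\le\sqrt L\,\|\eta\|=o(1)$, and so $\nu(N(y,y'))\le0.02$ for all pairs. It follows that
$$Y^3\Theta\le\Phi_{0.02}(t)-\mu_0\le3Y(t/L-0.9t^2).$$
Thus $t\le2/L$ and $Y^2\Theta\le\frac56L^{-2}$, so $\Theta\le L^{-2}$. A root of weight zero would contribute $(3-4/L)L^{-2}$ to $\Theta$. So all roots have positive weight.

If a non-root $y$ is not definite, its link avoids a second matching $J'$. We have
$$2\sum_{\rho\rho'\in J'}\nu_\rho\nu_{\rho'}\ge1/L-\|\eta\|^2\ge0.9/L,$$
so the bound (6) improves by at least $2x_y/L$. Edges containing $y$ and another non-root contribute at most $6x_yt\cdot0.02<2x_y/L$. We can therefore drop all such edges from the bound. Finally, $Y^3\Theta\ge\frac12\|\eta\|^2$. ∎

Fix $L\ge24C$ large enough for Lemma 9.

### 6.3 The finite family

Fix $r\ge3$ and a set $O$ of $r-3$ new vertices. For a $3$-graph $G$, let $G^+=\{e\cup O:e\in G\}$. By the AM–GM inequality, $\lambda(G^+)=c_r\lambda(G)$, where $c_r=27\,r!/(6r^r)$.

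Put $R^+=R\cup O$. By Lemma 9,
$$\lambda(G(A)^+-\rho)\le c_r\mu_0\qquad\text{for every }\rho\in R^+.\tag{7}$$

Let $\ell\ge r$ bound the number of variables in each axiom of $\mathcal K$. Choose $n_0\ge L$ with $(1-r^2/n_0)\psi(0)>\mu_0$, and put $s=n_0+\ell$. None of these constants depends on $\beta$. Finally, put
$$z_\beta=\frac{K_0+K_1(v_0+\beta/100)}p.$$

**Proposition 10.** *Let $\beta\in[1,2]$ be tame. Let $\mathcal F_\beta$ consist of the $s$-partite $r$-graphs on at most $N_0$ vertices that map to no $G(A)^+$ with $A\in\mathcal K_\beta$. If $N_0$ exceeds a bound computable from $k_0$, then $\mathcal F_\beta$ is nonempty and $\pi(\mathcal F_\beta)=c_r\psi(z_\beta)$.*

*Proof.* The family contains $K^r_{L+r}$, because no edge of $G(A)^+$ has three vertices outside $R^+$. The lower bound on the density follows from (F1), (5) and Lemma 7.

For the upper bound, suppose that $H$ is $\mathcal F_\beta$-hom-free, covers pairs, and has $\lambda(H)>c_r\psi(z_\beta)$.

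Sample $n_0$ vertices independently from an optimal weighting. The expected value of $P_H$ at the empirical distribution is at least $(1-r^2/n_0)\lambda(H)$. So some set $U$ of at most $n_0$ vertices has $\lambda(H[U])>c_r\mu_0$.

**Finding the roots.** A *probe* is a subgraph of one of the following two forms:

* $H[U\cup Z]$ with $|Z|\le\ell$;
* $\bigcup_{i=1}^jH[U\cup\{y_{i-1},y_i\}]$, where $1\le j\le k_0$ and $y_0,\dots,y_j$ are distinct.

In either case, colouring $U$ injectively and using $\ell$ further colours suffices to make all edges rainbow.

Say that an injection $\iota:R^+\to U$ *passes* a probe $T$ if, for some $A\in\mathcal K_\beta$, there is a homomorphism $T\to G(A)^+$ under which the preimage of each $\rho\in R^+$ is exactly $\{\iota(\rho)\}$.

We claim that some $\iota$ passes every probe. Otherwise, choose a failed probe $T_\iota$ for each $\iota$. Glue copies of these probes along $H[U]$, keeping them disjoint elsewhere. For each $u\in U$ and each other vertex $v$ of the result, add an edge consisting of $u$, $v$ and $r-2$ new vertices.

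The resulting $r$-graph $T^*$ is $s$-partite. Its order is bounded in terms of $k_0$, and we take $N_0$ to be at least this bound and at least $L+r$. Since $H$ covers pairs, $T^*\to H$. Hence $T^*\notin\mathcal F_\beta$, and there is a homomorphism $h:T^*\to G(A)^+$ with $A\in\mathcal K_\beta$.

By (7), $h(U)\supseteq R^+$. Choose $\iota(\rho)\in U$ with $h(\iota(\rho))=\rho$. The added edges ensure that no other vertex of $T_\iota$ maps to $\rho$. So $\iota$ passes $T_\iota$, a contradiction.

Use an injection that passes every probe to regard $R^+$ as a subset of $V(H)$. The probes of the first form show that $H=H_0^+$ for a framed $3$-graph $H_0$. This graph covers pairs, and $\lambda(H_0)>\psi(z_\beta)>\mu_0$.

**Recovering a structure.** The link of a definite vertex $y$ determines the label of its image under every passing homomorphism. Let $i(y)\in\mathbb Z_p$ be the index in this label, and let $\tau(y,y)$ be the sort.

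Distinct definite vertices $y,y'$ lie in an edge of $H_0$ with a root from some class $R_g$. The block containing $g-i(y)-i(y')$ determines, up to reversal, the type of the pair of elements underlying their images. If the two sorts differ, they fix the orientation. If they agree, the type is symmetric by Lemma 7(1).

We thus obtain a type $\tau(y,y')$ that is the same for every passing homomorphism of every probe containing $H[U\cup\{y,y'\}]$.

In particular, any $\ell$ or fewer definite vertices have the pair types of a tuple in a member of $\mathcal K$. So the relation "$\tau(y,y')$ asserts equality" is an equivalence relation that respects types. Its classes form a structure $A$ satisfying all the axioms.

An occurrence of a forbidden pattern in $A$ would have distinct elements, so it would lift to distinct vertices. A probe of the second form would then place the pattern in a member of $\mathcal K_\beta$, which is impossible. Hence $A\in\mathcal K_\beta$.

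Map each definite $y$ to $([y],i(y))\in A\times\mathbb Z_p$. By the probes of the first form, the set $N(y,y')$ in $H_0$ is contained in the corresponding set in $G(A)$. This set is nonempty when $y\ne y'$, so the map is injective.

Now take an optimal weighting of $H_0$ and apply Lemma 9. Bound the sum over definite vertices by Lemma 8, noting that their total weight is at most $t$ and that $z(A)\le z_\beta$. If there are no definite vertices, that sum is zero. We obtain
$$\begin{aligned}\lambda(H_0)&\le\Phi_0(t)-\tfrac12\|\eta\|^2+3(1-t)t^2\big(z_\beta+CL\|\eta\|^2\big)\\&\le\Phi_{z_\beta}(t)+\Big(\frac{12C}L-\frac12\Big)\|\eta\|^2\le\psi(z_\beta),\end{aligned}$$
a contradiction. ∎

## 7. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Fix $m\ge m_0(r,s)$, with $s$ as in Section 6.3. For $\beta\in[1,2]$, put
$$\Psi(\beta)=\lambda_m+m^{1-r}c_r\psi(z_\beta).$$
By Proposition 10 and Theorem 1, $\Psi(\beta)$ is the Turán density of a single $r$-graph whenever $\beta$ is tame.

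For $z\in[0,1]$, the maximisers of $\Phi_z$ stay away from $0$ and $1$. This is because $\Phi_z(0)=\mu_0<\psi(0)$ and $\Phi_z(1)=0$. If $t$ maximises $\Phi_z$ and $z'>z$, then
$$3(1-t)t^2(z'-z)\le\psi(z')-\psi(z)\le z'-z.$$
So $\Psi$ is increasing and bi-Lipschitz. Let $\mathcal I_r=\Psi([1,2])$.

By the Tarski–Seidenberg theorem, the relation $\Psi(\beta)\le\alpha$ is a fixed Boolean combination of polynomial inequalities with rational coefficients. It can therefore be tested in polynomial time for rational arguments.

Let $\alpha\in\mathcal I_r$ be tame. Approximate $\alpha$ to $k+O(1)$ bits and use bisection. This approximates $\beta=\Psi^{-1}(\alpha)$ to $k$ bits in time $2^{o(k)}$. So $\beta$ is tame, and $\alpha=\Psi(\beta)$ is the density of a single $r$-graph. ∎

*Proof of Corollary 4.* (1) Take a rational multiple of $e$ in $\mathcal I_r$.

(2) Fix a rational $\varepsilon>0$ with $q\pm\varepsilon\in\mathcal I_r$. For a Turing machine $M$, let $\alpha_M^\pm=q\pm\varepsilon2^{-T}$ if $M$ halts at time $T$, and let $\alpha^\pm_M=q$ if it never halts.

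Simulating $M$ for $k$ steps approximates these numbers within $2^{-k}$. The time taken is bounded by a fixed polynomial in $k$ and the size of $M$. Hence the program $e$ and the threshold $k_0$ for $\beta=\Psi^{-1}(\alpha_M^\pm)$ are computable from $M$.

The family $\mathcal F_\beta$ is computable too. Indeed, $\mathcal K_\beta$ is closed under substructures, so only structures with at most $N_0$ elements need to be examined.

Theorem 1 now produces $r$-graphs $F^\pm_M$ with $\pi(F_M^\pm)=\alpha_M^\pm$. Each of the statements $\pi(F_M^+)=q$, $\pi(F_M^+)\le q$ and $\pi(F_M^-)\ge q$ holds exactly when $M$ does not halt.

(3) Put $h(\alpha)=(1-\alpha)^{-1/(r-1)}$. Grosu [5] proved that the set of values $h(\pi(\mathcal F))$, over nonempty finite families $\mathcal F$ of $r$-graphs, is closed under addition.

The intervals $j\cdot h(\mathcal I_r)$, for $j=1,2,\dots$, cover a half-line. So every tame $\alpha<1$ close enough to $1$ satisfies $h(\alpha)=j\,h(\alpha')$ for some $j$ and some $\alpha'\in\mathcal I_r$. The number $\alpha'=1-j^{r-1}(1-\alpha)$ is tame, and Theorem 3 applies to it. ∎
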